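# Homoclinic tangencies are dense in the bifurcation locus of every family of complex Hénon maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every holomorphic family of complex Hénon maps the bifurcation locus is the closure of the set of parameters with a non-persistent homoclinic tangency. Dujardin and Lyubich proved this for maps of degree $d$ with $|\mathrm{Jac}|<d^{-2}$. We make no assumption on the Jacobian, so all dissipative and all conservative families are covered. We also prove that a branched holomorphic motion of $J^*$ forces every saddle to remain a saddle. This removes the "substantiality" hypothesis from that implication, as conjectured by Cantat and Dujardin.

## 1. Introduction

A *Hénon map* is a finite composition of maps $(x,y)\mapsto(P(x)-ay,x)$ of $\mathbb C^2$, with $a\ne0$ and $\deg P\ge2$. Every polynomial automorphism of $\mathbb C^2$ with positive entropy is conjugate to one [FM]. In a *holomorphic family* $(f_\lambda)_{\lambda\in\Lambda}$, the factors have fixed degrees and their coefficients are holomorphic on a connected complex manifold $\Lambda$. We write $d$ for the degree of $f_\lambda$, $K_\lambda$ for the set of points with bounded two-sided orbit, and $J^*_\lambda$ for the closure of the set of saddle periodic points (*saddles*).

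The family is *stable* on a ball $B\subset\Lambda$ if every saddle of every $f_\lambda$, $\lambda\in B$, continues holomorphically over $B$ as a saddle. Let $\mathrm{Stab}$ be the union of these balls. Its complement is the *bifurcation locus* $\mathrm{Bif}$. By Theorem B below, this notion of stability is the weak $J^*$-stability of [DL].

A *homoclinic tangency* of a saddle $o$ at $\lambda_*$ is a tangency between a local branch of $W^u(o)$ and a local branch of $W^s(o)$. The two branches move holomorphically with $\lambda$. The tangency is *non-persistent* if they are transverse for some parameters arbitrarily close to $\lambda_*$.

### Previous results

A conjecture of Palis predicts that homoclinic tangencies account for all bifurcations of surface diffeomorphisms. Pujals and Sambarino proved it in the $C^1$ topology [PS].

For complex Hénon maps, the main theorem of Dujardin and Lyubich [DL] states that homoclinic tangencies are dense in $\mathrm{Bif}$ provided that
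$$|\mathrm{Jac}\,f_\lambda|<d^{-2}.$$
Dujardin [D2] showed that, in the same range, the tangencies can be taken quadratic and unfolding with positive speed. Yampolsky and Yang [YY] used renormalization to construct a dense set of heteroclinic tangencies in the golden-mean semi-Siegel family with very small Jacobian, and so showed that this family is nowhere stable.

The proof in [DL] finds critical points in semi-parabolic basins and releases them by parabolic implosion. The first step uses Wiman's theorem, which requires the bound on the Jacobian. When $|\mathrm{Jac}|=1$ there are no semi-attracting parabolic points to start from. To my knowledge, no general density theorem was known anywhere in the range $d^{-2}\le|\mathrm{Jac}|\le d^{2}$.

### New results

**Theorem A.** *In any holomorphic family of Hénon maps, $\mathrm{Bif}$ is the closure of the set of parameters with a non-persistent homoclinic tangency. Moreover, let $\lambda_0\in\mathrm{Bif}$ and let $o$ be any saddle of $f_{\lambda_0}$. Then the continuation of $o$ has non-persistent homoclinic tangencies at parameters arbitrarily close to $\lambda_0$.*

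Call a holomorphic map $z:B\to\mathbb C^2$ a *section* if $z(\lambda)\in K_\lambda$ for all $\lambda\in B$.

**Theorem B.** *Let $B\subset\Lambda$ be a ball. Suppose that, for one $\lambda_1\in B$, every point of $J^*_{\lambda_1}$ is a limit of values $z(\lambda_1)$ of sections over $B$. Then the family is stable on $B$.*

For dissipative families, and for families satisfying a non-resonance condition called substantiality, this is due to [DL]. Cantat and Dujardin list six stability conditions, each implying the next, and conjecture that substantiality is not needed for their equivalence [CD, Proposition 2.2 and Remark 2.3]. The weakest condition says that saddles continue as periodic points. The strongest says that they continue as saddles. Theorem B therefore proves the conjecture.

**Corollary C.** *Let $\mathcal H$ be the space of all Hénon maps whose factors have given degrees.*

1. *In every holomorphic family, the stable parameters and the parameters with a homoclinic tangency together form a dense set.*
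2. *In $\mathcal H$, and in every family with $|\mathrm{Jac}|<1$, quadratic homoclinic tangencies unfolding with positive speed are dense in $\mathrm{Bif}$.*
3. *In $\mathcal H$, every bifurcation parameter with $|\mathrm{Jac}|<1$ is a limit of maps with infinitely many sinks.*

*Proof.* Part 1 follows directly from Theorem A. For the other parts, combine Theorem A with two results of Dujardin. In the families of part 2, every non-persistent homoclinic tangency is approximated by quadratic ones with positive speed [D2, Theorem A.1, Corollary A.2 and the paragraph after it]. In $\mathcal H$, every map with a homoclinic tangency and $|\mathrm{Jac}|\le1$ is a limit of maps with infinitely many sinks [D2, Theorem B.2]. ∎

Two examples illustrate the new range.

- Every quadratic Hénon map with a semi-Siegel, semi-Cremer or semi-parabolic fixed point, with any rotation number and any $0<|\mathrm{Jac}|<1$, is a limit of quadratic Hénon maps with infinitely many sinks. Unlike in [YY], the approximating maps need not keep the neutral multiplier.
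- In the conservative family $(x^2+c-y,x)$, every $c\in[-3,1]$ is a limit of complex parameters with homoclinic tangencies.

Avila, Lyubich and Zhang have announced a complex Newhouse theorem (see [D2]). Together with part 2, it would imply that $\mathrm{Bif}$ is the closure of its interior in every dissipative family. We do not use their result. We also do not address whether stability implies hyperbolicity, which is the remaining half of the complex Palis conjecture.

### Method

Suppose that there are no non-persistent tangencies over a parameter disc. The transverse heteroclinic points of two saddles then form a Riemann surface $Z$ that is unramified over the disc. A bifurcation can occur only if a heteroclinic point escapes to infinity in the intrinsic coordinates of the invariant manifolds. We exclude this by comparing the height $\ell$ of a point of $Z$ with the radius $r$ over which it can be continued.

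1. $Z$ avoids a moving Cantor set. This gives $\log(1/r)\gtrsim\ell$ along an escape, and it provides harmonic cut-off functions on $Z$ (§6).
2. If the two saddles have large coprime periods, a Denjoy–Carleman–Ahlfors argument gives $\log(1/r)\lesssim\ell$ everywhere (§7).
3. Beurling's estimate improves this to $\log(1/r)=o(\ell)$ along an escape, which contradicts step 1 (§§8–9).

The use of entire functions of finite order in this subject goes back to [BS6] and [DL]. The guiding analogy is the theorem of Bergweiler and Eremenko [BE] that indirect singularities of meromorphic functions of finite order are limits of critical points.

## 2. Background

We write $W^u(p)$ and $W^s(p)$ for the invariant manifolds of the point $p$, not of its orbit. The inverse of a family is conjugate to a family by $(x,y)\mapsto(y,x)$. Hence each fact below has a mirror image for $f^{-1}$.

**(F1)** [BS1] Let $K^\pm_\lambda$ be the sets of points with bounded forward and backward orbit. The sets $K_\lambda=K_\lambda^+\cap K_\lambda^-$ are locally uniformly bounded in $\lambda$. The Green function $G^+_\lambda(z)\ge0$ is continuous and plurisubharmonic in $(\lambda,z)$, and pluriharmonic where positive. It vanishes exactly on $K_\lambda^+$, and $G_\lambda^+\circ f_\lambda=d\,G_\lambda^+$.

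**(F2)** Let $p(\lambda)$ be a saddle of period $k$ over a ball, with unstable multiplier $u(\lambda)$. There are injective immersions $\psi^u_\lambda$ of $\mathbb C$ onto $W^u(p(\lambda))$, holomorphic in $(\lambda,t)$, with
$$\psi^u_\lambda(0)=p(\lambda),\qquad f_\lambda^k(\psi^u_\lambda(t))=\psi^u_\lambda(u(\lambda)t).$$
Since $W^u(p)\subset K^-$, Liouville's theorem gives $W^u(p)\not\subset K^+$. We write $\psi^s_\lambda$ for the corresponding parametrization of a stable manifold.

**(F3)** [BLS2] There are $(1+o(1))d^n$ saddles of period $n$. They equidistribute to the measure of maximal entropy, whose support is $J^*$.

**(F4)** [BLS1, §9], [DL, §5] A disc in $W^u(p)$ that meets both $K^+$ and its complement has a transverse intersection with the stable manifold of every saddle. For any saddles $p,q$, the transverse intersections of $W^u(p)$ and $W^s(q)$ form a dense subset of $J^*$.

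**(F5)** [BS3], [BS6] The Lyapunov exponents of the measure of maximal entropy satisfy
$$\chi^+\ge\log d,\qquad \chi^-\le-\log d,\qquad \chi^++\chi^-=\log|\mathrm{Jac}|,$$
and $\chi^+$ is plurisubharmonic in $\lambda$. Equality $\chi^+=\log d$ holds exactly when $f$ is unstably connected. For every saddle, the following alternative holds.

- If $\chi^+>\log d$, there is a bounded Jordan domain $A\subset\mathbb C$ such that $\psi^u(A)$ meets $K^+$ and $\psi^u(\partial A)$ does not.
- If $\chi^+=\log d$, the set $\{G^+\circ\psi^u>0\}$ has finitely many components. On each of them, $G^+\circ\psi^u$ is the real part of a conformal isomorphism onto the right half-plane.

We also use Smale's horseshoe theorem, the inclination lemma (which is locally uniform in parameters), and two estimates of harmonic measure [GM, Chapters III and IV].

**(H1)** Let $\Omega$ be a Jordan domain and $\zeta_0\in\Omega$. A boundary arc contained in $\{\operatorname{Re}\zeta\ge\operatorname{Re}\zeta_0+T\}$, where $T>0$, has harmonic measure at $\zeta_0$ at most
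$$\tfrac8\pi\exp\big(-\pi T^2/\operatorname{area}\Omega\big).$$
This is the Ahlfors–Beurling $\int dx/\theta(x)$ estimate combined with Cauchy–Schwarz.

**(H2)** (Beurling) Let $\Phi$ be subharmonic near $\overline D(a,\eta)$, with $0\le\Phi\le M$. Suppose $\Phi\le M'$ on a path joining $\overline D(a,\varepsilon)$ to $\partial D(a,\eta)$. Then
$$\Phi(a)\le M'+\tfrac4\pi M\sqrt{\varepsilon/\eta}.$$

## 3. The stability criterion

The rigidity and counting steps in this section follow [DL, §4]. The new step uses exponential convergence.

**Proof of Theorem B.** By (F1) and Montel's theorem, every point of $J^*_{\lambda_1}$ lies on a section over $B$.

*Step 1: local continuations extend.* Call a point of $K_{\lambda_1}$ *rigid* if no non-zero tangent vector there has a bounded two-sided orbit. Saddles are rigid. So are transverse intersections of their stable and unstable manifolds, because a vector with bounded two-sided orbit would be tangent to both manifolds.

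Two germs of sections $z,z'$ through a rigid point coincide. Otherwise, on some complex line through $\lambda_1$,
$$z(\lambda)-z'(\lambda)=w(\lambda-\lambda_1)^m+\cdots,\qquad w\neq0,\quad m\ge1 .$$
The $m$-th Taylor coefficient of $f^n_\lambda(z(\lambda))-f^n_\lambda(z'(\lambda))$ is then $Df^n_{\lambda_1}w$. By Cauchy's estimate it is bounded for $n\in\mathbb Z$, which contradicts rigidity.

Hence the local continuation of any saddle of $f_{\lambda_1}$, or of any transverse intersection, extends to a section over $B$.

*Step 2: saddles remain saddles.* Let $p$ be a saddle of $f_{\lambda_1}$, fixed by the iterate $F$, and let $z\ne p$ be a transverse homoclinic point of $p$. Extend both to sections. By the identity theorem, $F_\lambda(p(\lambda))=p(\lambda)$ on $B$. The holomorphic maps
$$\lambda\mapsto F_\lambda^{\pm n}(z(\lambda))-p(\lambda),\qquad n\ge0,$$
are locally uniformly bounded on $B$. Near $\lambda_1$ they decay exponentially in $n$, uniformly in $\lambda$. By the two-constants theorem they decay exponentially at every $\lambda\in B$.

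Suppose $z(\lambda)\ne p(\lambda)$. If $DF_\lambda(p(\lambda))$ had no eigenvalue of modulus less than $1$, then for every $\varepsilon>0$ there would be a norm with
$$\|F_\lambda(w)-p(\lambda)\|\ge(1-\varepsilon)\|w-p(\lambda)\|$$
for $w$ near $p(\lambda)$. This is incompatible with exponential decay. The same argument applies to $F_\lambda^{-1}$. So $p(\lambda)$ is a saddle outside the proper analytic set $\{z=p\}$.

By Riemann's extension theorem, the stable multiplier and the inverse of the unstable multiplier extend holomorphically across this set. By the maximum principle both keep modulus less than $1$. Thus $p(\lambda)$ is a saddle throughout $B$.

*Step 3: other base points.* Distinct saddles have disjoint continuations, because saddles are simple periodic points. At any $\lambda_2\in B$, these continuations therefore give $(1+o(1))d^n$ saddles of period $n$. By (F3) they are dense in $J^*_{\lambda_2}$. So the hypothesis holds at $\lambda_2$, and Steps 1 and 2 apply there too. ∎

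**Lemma 3.1.** *Suppose the family is stable on $B$, and let $p,q$ be saddles. If $\psi^u_{\lambda_1}(t)=\psi^s_{\lambda_1}(s)$ is a transverse intersection of $W^u(p)$ and $W^s(q)$, its local continuation $(t(\lambda),s(\lambda))$ extends holomorphically to $B$.*

*Proof.* The saddles are sections, so Step 1 extends the intersection point to a section $z$. Let $F$ be an iterate fixing $p$ and $q$. By Vitali's theorem, $F^{-n}_\lambda(z(\lambda))\to p(\lambda)$ locally uniformly on $B$. So, locally in $\lambda$, some fixed backward iterate of $z(\lambda)$ lies in the local unstable manifold of $p(\lambda)$. It follows that $t(\lambda)=(\psi_\lambda^u)^{-1}(z(\lambda))$ is defined and holomorphic. The argument for $s$ is the same. ∎

## 4. Local structure at a tangency

For a fixed map and saddles $p,q$, the solutions of $\psi^u(t)=\psi^s(s)$ are isolated in $\mathbb C^2$. Indeed, since both parametrizations are injective, an irreducible curve of solutions would be the graph of a univalent function $s(t)$ on a domain $O$, tending to $\infty$ at $\partial O$. Radó's theorem, applied to $1/s$ extended by zero, shows that $O$ is dense in $\mathbb C$. Then $W^u(p)\subset K^+$, contrary to (F2).

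Now let $\Lambda$ be one-dimensional. Suppose that branches of $W^u(p)$ and $W^s(q)$ are tangent at $\lambda_*$. Choose local coordinates, holomorphic in $\lambda$, in which the branches are respectively
$$\{y=g(\lambda,x)\}\quad\text{and}\quad\{y=0\},\qquad |x|\le\varepsilon .$$
Here $g(\lambda_*,\cdot)$ vanishes only at $0$, to a finite order $m\ge2$. For $\lambda$ in the closure of a small disc $D\ni\lambda_*$, the function $g(\lambda,\cdot)$ has $m$ zeros, all in $|x|<\varepsilon/2$.

**Lemma 4.1.** *Assume one of the following:*

*(a) some saddle $o\ne q$ has no non-persistent homoclinic tangency at any parameter near $\lambda_*$;*

*(b) $\lambda_*\in\mathrm{Stab}$.*

*Then, for $\lambda$ near $\lambda_*$, the function $g(\lambda,\cdot)$ has a single zero, of multiplicity $m$.*

*Proof.* In case (b), choose any saddle $o\neq q$. Shrink $D$ so that the assumption holds on it. By (F4) and the inclination lemma, after shrinking $D$ again, $W^s(o)$ contains graphs $y=a_j(\lambda,x)$ with $a_j\to0$ uniformly. The $a_j$ vanish nowhere, because $W^s(o)\cap W^s(q)=\emptyset$.

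For large $j$, the $m$ zeros of $(g-a_j)(\lambda_*,\cdot)$ are simple. This is [BLS1, Lemma 6.4], and we recall a proof. These zeros are non-zero and tend to $0$. At a multiple zero $x$ we would have
$$a_j'/a_j=g'/g=m/x+O(1).$$
But Harnack's inequality for the positive harmonic function $-\log|a_j|$ gives
$$|a_j'/a_j|\le C\log(1/|a_j|)=C\log(1/|g|)=O(\log(1/|x|))$$
at $x$. These estimates are incompatible for small $x$.

*Case (a).* Similarly, $W^u(o)$ contains graphs $y=g+b_i$ with $b_i\to0$. Choose $i=i(j)\ge j$ so large that $g+b_i-a_j$ has simple zeros at $\lambda_*$. The discriminant of its Weierstrass polynomial is then not identically zero on $D$. A zero of this discriminant would give a non-persistent homoclinic tangency of $o$. So the zero set of $g+b_i-a_j$ consists of $m$ disjoint holomorphic graphs over $D$.

Along a subsequence, these graphs converge to the zeros $x_1(\lambda),\dots,x_m(\lambda)$ of $g$. By Hurwitz's theorem, any two limit graphs are disjoint or equal. They all pass through $(\lambda_*,0)$, so they are equal.

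*Case (b).* By Lemma 3.1, the simple zeros of $(g-a_j)(\lambda_*,\cdot)$ continue to holomorphic functions $\xi_{j,1},\dots,\xi_{j,m}$ on $D$. The continued intersections cannot leave the two branches, since $g-a_j$ has no zeros with $\varepsilon/2\le|x|\le\varepsilon$.

Along a subsequence, these functions converge to the zeros $x_1,\dots,x_m$ of $g$. Since $a_j$ vanishes nowhere, $\xi_{j,1}-x_i$ vanishes nowhere. Its limit $x_1-x_i$ vanishes at $\lambda_*$, and hence vanishes identically by Hurwitz's theorem. ∎

Case (b) shows that a parameter with a non-persistent tangency lies in $\mathrm{Bif}$. If $\dim\Lambda>1$, restrict to a line on which the discriminant of $g$ is not identically zero.

The rest of Theorem A follows from the next statement.

**Proposition 4.2.** *Let $\Lambda$ be a disc over which a saddle $o$ persists. If $o$ has no non-persistent homoclinic tangency at any parameter of $\Lambda$, then $\mathrm{Stab}=\Lambda$.*

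**Proof of Theorem A from Proposition 4.2.** Let $B$ be a small ball around $\lambda_0\in\mathrm{Bif}$ over which $o$ persists. The family is not stable on $B$. So some saddle at some $\lambda_1\in B$ fails to continue as a saddle along a segment in $B$ starting at $\lambda_1$.

The complex line containing this segment meets $B$ in a disc. The restricted family has a bifurcation parameter, since otherwise the saddle would continue along the segment. By Proposition 4.2, $o$ has a non-persistent homoclinic tangency in this disc. ∎

The remaining sections prove Proposition 4.2. Its hypotheses are assumed throughout.

## 5. The heteroclinic curve

Fix $\lambda_0\in\Lambda$. Replacing the family by an iterate changes neither the hypothesis nor the conclusion. By (F4) and Smale's theorem, we may thus assume that $f_{\lambda_0}$ has a hyperbolic horseshoe conjugate to the full shift on $\Sigma=\{0,1\}^{\mathbb Z}$.

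The horseshoe persists and moves holomorphically [J]. For $\lambda$ near the closure of a small disc $\Delta\ni\lambda_0$, we obtain embeddings $h_\lambda:\Sigma\to K_\lambda$ conjugating the shift to $f_\lambda$. They are holomorphic in $\lambda$ and jointly continuous. We will show that $\Delta\subset\mathrm{Stab}$.

Choose constants $0<\kappa\le L$ such that, for all $\lambda\in\overline\Delta$:

- every point of period $n$ in the horseshoe has one multiplier of modulus at least $e^{\kappa n}$ and one of modulus at most $e^{-\kappa n}$;
- $f_\lambda^{\pm1}$ are $e^L$-Lipschitz on a fixed ball containing the $1$-neighbourhood of every $K_\lambda$.

Put
$$\rho=\frac{\log d}{\kappa},\qquad\beta=2+\frac{4L}{\kappa}.$$
Then fix an integer $k\ge2$, larger than $1/\kappa$ and than the period of $o$, with
$$k>16\rho\beta. \tag{1}$$

Let $p$ and $q$ be points of the horseshoe of exact periods $k$ and $k+1$. Parametrize $W^u(p)$ and $W^s(q)$ so that
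$$f_\lambda^{k}\psi^u_\lambda(t)=\psi^u_\lambda(u(\lambda)t),\qquad f_\lambda^{-(k+1)}\psi^s_\lambda(s)=\psi^s_\lambda(v(\lambda)s).$$
Both $|u|$ and $|v|$ are bounded and at least $e$. From now on, constants may depend on all these choices.

On compact sets, $\log^+\|f_\lambda^{\pm n}\|\le Cd^n$. The functional equations therefore give, uniformly on $\overline\Delta$,
$$\log^+\|\psi^u_\lambda(t)\|\le C(1+|t|)^\rho,\qquad \log^+\|\psi^s_\lambda(s)\|\le C(1+|s|)^\rho . \tag{2}$$
The exponent $\rho$ does not depend on $k$, which is what makes the choice (1) useful.

Define
$$Z=\{(\lambda,t,s)\in\Delta\times\mathbb C^2:\ \psi^u_\lambda(t)=\psi^s_\lambda(s)\text{ is a transverse intersection}\}.$$
The projection $\pi:Z\to\Delta$ is a local biholomorphism, and $t,s\ne0$ on $Z$. By Lemma 4.1(a), a tangency is never a limit of points of $Z$. Hence **$Z$ is closed in $\Delta\times\mathbb C^2$.**

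For $z=(\lambda,t,s)\in Z$, define the *height*
$$\ell(z)=1+\log^+|t|+\log^+|s| .$$
Let $D_z\subset\Delta$ be the largest disc centred at $\lambda$ over which the local inverse of $\pi$ at $z$ extends holomorphically. Let $r(z)$ be its radius, and let $\sigma_z:D_z\to Z$ be the extension.

There is a point $\lambda_*\in\partial D_z$ that either lies on $\partial\Delta$ or is a point across which $\sigma_z$ does not extend. For $\lambda'\in D_z$ we have
$$r(z)-|\lambda'-\lambda|\ \le\ r(\sigma_z(\lambda'))\ \le\ |\lambda'-\lambda_*| . \tag{3}$$
Thus $r$ is continuous. Also, $-\log r$ has a local harmonic minorant that agrees with it at $z$, namely $-\log|\pi-\lambda_*|$. Hence **$-\log r$ is subharmonic on $Z$.**

Call $\lambda_*\in\Delta$ an *escape parameter* if it lies on some $\partial D_z$ and $\sigma_z$ does not extend across it.

**Lemma 5.1.**

1. *In this situation, $\ell(\sigma_z(\lambda'))\to\infty$ as $\lambda'\to\lambda_*$.*
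2. *For each compact $\Gamma\subset\Delta\cap\mathrm{Stab}$, the function $r$ has a positive lower bound on $\pi^{-1}(\Gamma)$. In particular, escape parameters lie in $\mathrm{Bif}$.*
3. *An open subset of $\Delta$ containing no escape parameter lies in $\mathrm{Stab}$.*

*Proof.* (1) Since $Z$ is closed, a finite cluster value would be a point $z_*\in Z$ over $\lambda_*$. Near $z_*$, the curve $Z$ is a single graph over a disc $D_*$. The map $\sigma_z$ would agree with this graph on the connected set $D_z\cap D_*$, and so would extend across $\lambda_*$.

(2) The lower bound follows from Lemma 3.1 and compactness. The second assertion then follows from (3).

(3) Let $D$ be a disc in the open set, with centre $\lambda_1$. Every $\sigma_z$ with $\pi(z)=\lambda_1$ is defined on $D$. By (F4), this gives sections through a dense subset of $J^*_{\lambda_1}$. Apply Theorem B. ∎

It remains to prove that there are no escape parameters.

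## 6. A Cantor set omitted by $Z$

**Lemma 6.1.** *There are a compact probability space $(X,\nu)$, holomorphic functions $t_\alpha:\Delta\to\mathbb C$ depending continuously on $\alpha\in X$, and constants $C,\gamma>0$ such that:*

1. *$C^{-1}\le|t_\alpha|\le C$;*
2. *$\nu\{\alpha:|t_\alpha(\lambda)-w|<\varepsilon\}\le C\varepsilon^\gamma$ for all $\lambda\in\Delta$, $w\in\mathbb C$ and $\varepsilon>0$;*
3. *for almost every $\alpha$, we have $t\ne u(\lambda)^nt_\alpha(\lambda)$ for all $(\lambda,t,s)\in Z$ and all $n\in\mathbb Z$.*

*There are similar functions $s_\alpha$ for the coordinate $s$ and the multiplier $v$.*

*Proof.* Let $\omega\in\Sigma$ be the code of $p$. Let $X$ consist of the sequences $\alpha$ with $\alpha_i=\omega_i$ for $i<0$ and $\alpha_0\neq\omega_0$. Give $(\alpha_i)_{i\ge1}$ the fair coin-tossing measure $\nu$.

The points $h_\lambda(\alpha)$ differ from $p(\lambda)$ and converge to it uniformly under iteration of $f_\lambda^{-k}$. So $h_\lambda(\alpha)=\psi^u_\lambda(t_\alpha(\lambda))$, where $t_\alpha(\lambda)$ is holomorphic in $\lambda$, and continuous and non-zero on $\overline\Delta\times X$. This proves (1).

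The images of the cylinders $\{\alpha_0=0\}$ and $\{\alpha_0=1\}$ are uniformly separated. If $\alpha_j\ne\alpha'_j$ for some $j\ge1$, the Lipschitz bound therefore gives $\|h_\lambda(\alpha)-h_\lambda(\alpha')\|\ge ce^{-Lj}$. Hence $|t_\alpha-t_{\alpha'}|\ge c'e^{-Lj}$. So the set of $\alpha$ for which $t_\alpha(\lambda)$ lies in a given open disc of diameter $c'e^{-Lj}$ has measure at most $2^{-j}$. This proves (2).

Finally, $h_\lambda(\alpha)$ is forward asymptotic to the orbit of $q$ only if $\alpha$ is eventually periodic. There are only countably many such $\alpha$, which proves (3). ∎

**Lemma 6.2 (escape is slow).** *Let $\lambda_*\in\partial D_z$ be an escape parameter for $\sigma_z$. Let $z_\tau$ be the image under $\sigma_z$ of the point at distance $\tau$ from $\lambda_*$ on the radius ending at $\lambda_*$. Then, for small $\tau$,*
$$r(z_\tau)\le\tau,\qquad \ell(z_\tau)\le C\log(1/\tau).$$

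*Proof.* The first inequality is part of (3). Write $\sigma_z(\lambda)=(\lambda,t(\lambda),s(\lambda))$ and put
$$a(\lambda)=\frac{\log^+|t(\lambda)|}{\log|u(\lambda)|}.$$
Fix $\alpha$ satisfying Lemma 6.1(3). Let $\lambda'=\pi(z_\tau)$ and $n=\lceil a(\lambda')\rceil$.

On $D(\lambda',\tau)$, the function $t/(u^nt_\alpha)$ omits $0$ and $1$. Its modulus at the centre is at most $C$. By Schottky's theorem it is bounded by a uniform constant on $\overline D(\lambda',\tau/2)$. So $a\le a(\lambda')+C'$ there.

Thus $a$ increases by at most $C'$ each time $\tau$ is halved. The same argument applies to $s$. ∎

**Lemma 6.3 (harmonic cut-offs).** *There are a constant $C_0$ and harmonic functions $\Theta_n\ge0$ on $Z$, for $n\ge1$, such that*
$$\Theta_n\ge\ell-C_0n\ \text{ on }Z,\qquad \Theta_n\le C_0\ \text{ on }\{\ell\le n\}.$$

*Proof.* Parts (1) and (2) of Lemma 6.1 give
$$\int\log\Big|1-\frac{w}{t_\alpha(\lambda)}\Big|\,d\nu(\alpha)=\log^+|w|+O(1),$$
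uniformly in $w\in\mathbb C$ and $\lambda\in\Delta$. Define
$$\Theta_n=\int\log\Big|1-\frac{t}{u^nt_\alpha}\Big|\,d\nu+\int\log\Big|1-\frac{s}{v^ns_\alpha}\Big|\,d\nu+C ,$$
where $C$ is a large constant independent of $n$. Then $\Theta_n\ge0$, and
$$\Theta_n=\log^+|t/u^n|+\log^+|s/v^n|+O(1)$$
uniformly in $n$. Both required inequalities follow, because $|u|$ and $|v|$ are bounded and at least $e$.

By Lemma 6.1(3), almost every integrand is harmonic on $Z$. The integrands are locally uniformly bounded above, and the integrals are locally bounded. By Fubini's theorem $\Theta_n$ has the mean value property, so it is harmonic. ∎

## 7. A polynomial lower bound for the radius

**Proposition 7.1.** *For each compact $\Delta'\subset\Delta$ there is $N$ such that $-\log r\le N\ell$ on $\pi^{-1}(\Delta')$.*

*Proof.* Put $N_0=2+8L/\kappa$. The sets $\{\ell\le C\}\cap\pi^{-1}(\Delta')$ are compact, and $r$ is positive and continuous. So if the proposition fails, there is a sequence of points $z_1=(\lambda_1,t_1,s_1)$ with
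$$R:=e^{\ell(z_1)}\to\infty,\qquad r(z_1)<R^{-N_0},\qquad \lambda_1\to\lambda_\infty\in\Delta'.$$
All asymptotic statements below refer to this sequence.

*Step 1: a long path over a tiny parameter disc.* For large $R$, the closed disc $\overline{D_{z_1}}$ lies in $\Delta$, so its boundary contains an escape parameter for $\sigma_{z_1}$. By Lemma 5.1(1), there is a path in $Z$ starting at $z_1$ along which $|\lambda-\lambda_1|<R^{-N_0}$ and $\max(|t|,|s|)\to\infty$.

Initially $|t|,|s|\le R$. Stop the path when $\max(|t|,|s|)$ first equals $R^2$. Assume for now that $|t|=R^2$ at the endpoint.

*Step 2: freezing the parameter.* Choose a multiple $m$ of $k(k+1)$ with $3\log R\le\kappa m\le4\log R$. Put $U(\lambda)=u(\lambda)^{m/k}$, so that
$$R^3\le|U|\le R^{4L/\kappa}.$$
For a point $(\lambda,t,s)$ of the path, let $w=t/U(\lambda)$. Then $|w|\le1/R$, and
$$f_\lambda^{2m}\big(\psi^u_\lambda(w)\big)=f^m_\lambda\big(\psi^s_\lambda(s)\big)=\psi^s_\lambda\big(v(\lambda)^{-m/(k+1)}s\big)=q(\lambda_1)+O(1/R).$$

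Let $e_j$ be the distance between $f^j_\lambda(\psi^u_\lambda(w))$ and $f^j_{\lambda_1}(\psi^u_{\lambda_1}(w))$. We have $e_0=O(R^{-N_0})$. The first of these orbits lies in $K_\lambda$, so
$$e_{j+1}\le e^Le_j+CR^{-N_0}\qquad\text{as long as }e_j\le1 .$$
By induction, $e_j=O(e^{2Lm}R^{-N_0})=O(R^{-2})$ for $j\le2m$. Therefore
$$\psi^u_{\lambda_1}\big(U(\lambda_1)^2w\big)=q(\lambda_1)+O(1/R). \tag{4}$$

Let $\Gamma_0\subset\mathbb C$ be the path traced by $U(\lambda_1)^2w$. Since $U(\lambda_1)/U(\lambda)=1+O(mR^{-N_0})$, its points equal $(1+o(1))\,U(\lambda_1)\,t$. Hence, for large $R$, each of the paths
$$\Gamma_j=u(\lambda_1)^j\,\Gamma_0,\qquad 0\le j<k,$$
crosses the annulus
$$\mathcal A=\big\{\,|U(\lambda_1)|R^{5/4}<|\zeta|<|U(\lambda_1)|R^{7/4}\,\big\}\subset D(0,R^\beta).$$
By (4), the values of $\psi^u_{\lambda_1}$ on $\Gamma_j$ converge uniformly to
$$q_j=f_{\lambda_\infty}^{jk}(q(\lambda_\infty)).$$
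These $k$ points are distinct, because $q$ has exact period $k+1$.

*Step 3: too many approximate asymptotic values.* Choose a polynomial $P$ on $\mathbb C^2$ with $P(q_j)=j$, and put $Q(x)=\prod_{j=0}^{k-1}(x-j)$. Choose $\delta>0$ such that $|Q|\ge e\delta$ on all the circles $|x-j|=1/3$. Define
$$E=P\circ\psi^u_{\lambda_1},\qquad \varphi=\log\big(|Q\circ E|/\delta\big).$$
The function $\varphi$ is subharmonic, and (2) gives $\varphi\le CR^{\rho\beta}$ on $\overline{\mathcal A}$.

For large $R$, we have $\varphi<0$ and $|E-j|<1/3$ on $\Gamma_j$. These conditions are open, so we may replace each $\Gamma_j$ by a simple polygonal crosscut of $\mathcal A$ that joins the two boundary circles and satisfies the same conditions. The crosscuts are disjoint, and they divide $\mathcal A$ into $k$ quadrilaterals.

In the coordinate $\log\zeta$, the annulus is a cylinder of circumference $2\pi$ and length $2T$, where $T=\frac14\log R$. So one of the quadrilaterals, $\Omega$, has area at most $4\pi T/k$ in this coordinate.

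The middle circle of the cylinder contains an arc in $\overline\Omega$ joining the two sides $\Gamma_i$ and $\Gamma_j$ of $\Omega$, with $i\ne j$. Along this arc, $E$ crosses the circle $|x-i|=1/3$. So there is a point $\zeta_0\in\Omega$ on the middle circle with $\varphi(\zeta_0)\ge1$.

By (H1), applied to a lift of $\Omega$, each of the two ends of $\Omega$ has harmonic measure at $\zeta_0$ at most
$$\tfrac8\pi e^{-kT/4}=\tfrac8\pi R^{-k/16}.$$
Since $\varphi<0$ on the two sides,
$$1\le\varphi(\zeta_0)\le CR^{\rho\beta-k/16}.$$
By (1), this is impossible for large $R$.

If instead $|s|=R^2$ at the end of Step 1, exchange the roles of $(f,p,t)$ and $(f^{-1},q,s)$. The $k$ points $f^{-j(k+1)}(p)$, $0\le j<k$, are distinct because $p$ has exact period $k$. The same argument gives the same contradiction. ∎

## 8. Removing escape parameters

Say that $\mathrm{Stab}$ is *thick* at $\lambda_*\in\Delta$ if there is $\eta>0$, with $\overline D(\lambda_*,3\eta)\subset\Delta$, such that for every $\varepsilon>0$ some path in $\mathrm{Stab}\cap\Delta$ joins $D(\lambda_*,\varepsilon)$ to $\partial D(\lambda_*,2\eta)$.

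**Proposition 8.1.** *If $\mathrm{Stab}$ is thick at $\lambda_*$, then $\lambda_*$ is not an escape parameter.*

*Proof.* Let $D=D(\lambda_*,3\eta)$, and take $N$ from Proposition 7.1 for $\overline D$. The functions
$$H_n=-\log r-(N+1)\Theta_n$$
are continuous and subharmonic on $Z$. Put $C_1=(N+1)C_0$. Lemma 6.3 gives
$$H_n\le C_1n-\ell\qquad\text{on }\pi^{-1}(\overline D). \tag{5}$$
For $\lambda\in D$, define
$$\Phi_n(\lambda)=\max\Big(0,\ \sup_{\pi(z)=\lambda}H_n(z)\Big).$$

By (5), the set $\{H_n\ge0\}\cap\pi^{-1}(\overline D)$ is compact. Hence $\Phi_n$ is upper semicontinuous, and wherever $\Phi_n(\lambda)>0$ the supremum is attained at some $z$. In that case $H_n\circ\sigma_z$ is a local subharmonic minorant of $\Phi_n$ that agrees with it at $\lambda$. It follows that $\Phi_n$ is subharmonic, with $0\le\Phi_n\le C_1n$.

Fix $0<\varepsilon<\eta/2$, and take a path $\Gamma$ as in the definition of thickness. By Lemma 5.1(2) and $\Theta_n\ge0$, there is a constant $C_\Gamma$, **independent of $n$**, such that $\Phi_n\le C_\Gamma$ on $\Gamma\cap D$.

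If $|\lambda-\lambda_*|<\varepsilon$, then $\Gamma$ joins $D(\lambda,2\varepsilon)$ to $\partial D(\lambda,\eta)$. By (H2),
$$\Phi_n(\lambda)\le C_\Gamma+\tfrac4\pi C_1\,n\sqrt{2\varepsilon/\eta}.$$
For $z\in Z$ over such a parameter, choose $n=\lceil\ell(z)\rceil\le2\ell(z)$. Then $\Theta_n(z)\le C_0$, and we obtain
$$-\log r(z)\le C_2\sqrt\varepsilon\;\ell(z)+C_\Gamma+C_1, \tag{6}$$
where $C_2$ does not depend on $\varepsilon$.

Suppose $\lambda_*$ is an escape parameter. Apply (6) to the points $z_\tau$ of Lemma 6.2. For small $\tau$,
$$\log(1/\tau)\le CC_2\sqrt\varepsilon\,\log(1/\tau)+C_\Gamma+C_1 .$$
Choose $\varepsilon$ with $CC_2\sqrt\varepsilon<1$ and let $\tau\to0$. This is a contradiction. ∎

## 9. The stable set is thick

We need two sources of stable parameters. The first uses the compact pieces of invariant manifolds that exist when the Julia set is disconnected (compare [D1]).

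**Lemma 9.1.** *If $\lambda_1\in\Delta$ satisfies $\chi^+(\lambda_1)>\log d$ and $\chi^-(\lambda_1)<-\log d$, then $\lambda_1\in\mathrm{Stab}$.*

*Proof.* Take Jordan domains $A^u$ for $\psi^u_{\lambda_1}$ and $A^s$ for $\psi^s_{\lambda_1}$ as in (F5). For $\lambda$ in a small disc $D\ni\lambda_1$,
$$\psi^u_\lambda(\partial A^u)\cap K^+_\lambda=\emptyset,\qquad \psi^s_\lambda(\partial A^s)\cap K^-_\lambda=\emptyset .$$
For $m$ a positive multiple of $k(k+1)$, let
$$Z_m=\big\{(\lambda,t,s)\in\pi^{-1}(D):\ t\in u(\lambda)^{m/k}A^u,\ \ s\in v(\lambda)^{m/(k+1)}A^s\big\}.$$
Heteroclinic points lie in $K_\lambda$. So, for points of $Z$ over $D$, neither $t$ nor $s$ can lie on the boundary of the domain prescribed for it. Since $Z$ is closed, $Z_m\to D$ is a proper local biholomorphism. Thus $Z_m$ is a finite union of graphs over $D$.

Consequently every transverse intersection of $f_{\lambda_1}^{m}(\psi_{\lambda_1}^u(A^u))$ and $f_{\lambda_1}^{-m}(\psi_{\lambda_1}^s(A^s))$ lies on a section over $D$.

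Let $p'$ be any saddle of $f_{\lambda_1}$. By (F4), $\psi_{\lambda_1}^u(A^u)$ crosses $W^s(p')$ transversally, and $\psi_{\lambda_1}^s(A^s)$ crosses $W^u(p')$ transversally. By the inclination lemma, the intersections above accumulate at $p'$ as $m\to\infty$. Theorem B now applies. ∎

The next lemma is [DL, Theorem 5.7] for dissipative families. With Theorem B, their approach works for every Jacobian.

**Lemma 9.2.** *If $\chi^+\equiv\log d$ near $\lambda_1\in\Delta$, then $\lambda_1\in\mathrm{Stab}$.*

*Proof.* Put $g_\lambda=G^+_\lambda\circ\psi^u_\lambda$. By (F5), the set $\{g_{\lambda_1}>0\}$ has finitely many components $O_i$. Multiplication by $u(\lambda_1)$ permutes them, so some power $U=u^n$ preserves each of them at $\lambda_1$. With $b=d^{kn}$, we have $g_\lambda(U(\lambda)t)=b\,g_\lambda(t)$.

Choose $t_i\in O_i$ and a path in $O_i$ from $t_i$ to $U(\lambda_1)t_i$. For $\lambda$ in a small disc $D\ni\lambda_1$, the component $O_i(\lambda)$ of $\{g_\lambda>0\}$ containing $t_i$ also contains $U(\lambda)t_i$. It is therefore invariant under $U(\lambda)$.

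Let $\phi_\lambda$ be a conformal map of $O_i(\lambda)$ onto the right half-plane with real part $g_\lambda$. Adding an imaginary constant, we arrange that $\phi_\lambda(U(\lambda)t)=b\,\phi_\lambda(t)$. Then
$$\phi_\lambda(t)=\frac1{b-1}\int_t^{U(\lambda)t}2\,\frac{\partial g_\lambda}{\partial\zeta}\,d\zeta ,$$
where the integral is taken along a path in $O_i(\lambda)$. By (F1) the integrand is holomorphic in $(\lambda,\zeta)$. So $\phi_\lambda(t)$ is holomorphic in $(\lambda,t)$.

Thus $\phi_\lambda^{-1}\circ\phi_{\lambda_1}$ is a holomorphic motion of $O_i$ in $\mathbb C$. By the one-dimensional $\lambda$-lemma it extends to the closure, and it carries $\partial O_i$ to $\partial O_i(\lambda)\subset\{g_\lambda=0\}$. Composing with $\psi^u_\lambda$ gives sections over $D$ through every point of $\psi^u_{\lambda_1}(\partial\{g_{\lambda_1}>0\})$.

This set contains every transverse intersection of $W^u(p)$ and $W^s(q)$. Otherwise a disc transverse to $W^s(q)$ would lie in $K^+$, and the inclination lemma would give $W^u(q)\subset K^+$, contrary to (F2). By (F4) and Theorem B, the family is stable on $D$. ∎

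**Proof of Proposition 4.2.** Suppose that $\lambda_*\in\Delta$ is an escape parameter. By Lemma 5.1(2), $\lambda_*\in\mathrm{Bif}$. We show that $\mathrm{Stab}$ is thick at $\lambda_*$, which contradicts Proposition 8.1.

*Case 1: $|\mathrm{Jac}|\le1$ near $\lambda_*$.* Choose a disc $\overline D(\lambda_*,3\eta)\subset\Delta$ on which this holds. There, $\chi^+>\log d$ implies
$$\chi^-=\log|\mathrm{Jac}|-\chi^+<-\log d .$$
By Lemma 9.1, $\chi^+=\log d$ at every point of $\mathrm{Bif}$ in this disc.

By Lemma 9.2, there are parameters $\lambda'$ arbitrarily close to $\lambda_*$ with $\chi^+(\lambda')>\log d$. They are stable. Let $\Omega$ be the component of $\mathrm{Stab}\cap\Delta$ containing such a $\lambda'$.

If $\Omega\subset D(\lambda_*,2\eta)$, then $\partial\Omega\subset\mathrm{Bif}$, so $\chi^+=\log d$ on $\partial\Omega$. This contradicts the maximum principle for $\chi^+$. Hence $\Omega$ contains a path from $\lambda'$ to $\partial D(\lambda_*,2\eta)$, and $\mathrm{Stab}$ is thick at $\lambda_*$.

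*Case 2: $|\mathrm{Jac}|\ge1$ near $\lambda_*$.* This is the mirror image of Case 1, with $-\chi^-$ in place of $\chi^+$.

*Case 3: $\mathrm{Jac}$ is non-constant and $|\mathrm{Jac}\,f_{\lambda_*}|=1$.* By Case 1, the open set $\Delta\cap\{|\mathrm{Jac}|<1\}$ contains no escape parameter. By Lemma 5.1(3), it lies in $\mathrm{Stab}$. Since $\mathrm{Jac}$ is a non-constant holomorphic function, this set contains an arc ending at $\lambda_*$. So $\mathrm{Stab}$ is again thick at $\lambda_*$.

These cases are exhaustive, so there are no escape parameters. By Lemma 5.1(3), $\Delta\subset\mathrm{Stab}$. Since $\lambda_0$ was arbitrary, Proposition 4.2 follows, and with it Theorem A. ∎
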